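\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{case}{Case}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[Regulators of symmetric cubes]{Torsion points and regulators of symmetric cubes of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Elliptic polylogarithms give regulators for $L(\Sym^nE,s)$ at $s=n+1$. The first value lying strictly between $s=(n+2)/2$ and $s=n+1$ is $L(\Sym^3E,3)$, and there the regulator vanishes whenever $j(E)$ is transcendental. We construct explicit integral classes in $K_2(E^3)$ with nonzero regulator on the symmetric cube for infinitely many non-CM elliptic curves over number fields. This proves the surjectivity statement in Beilinson's conjecture on $L(\Sym^3E,3)$ for the elliptic curves over $\Q$ of conductors $20$ and $24$.
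\end{abstract}

\maketitle

\section{Introduction}\label{Sec:Intro}

Let $E$ be an elliptic curve over a field $K\subset\C$. The signed permutation matrices of size $n$ act on $E^n$. Let $\varepsilon$ be the determinant character of this group. The $\varepsilon$-part of the cohomology of $E^n$ is $\Sym^nH^1(E)$, placed in degree $n$. For an integer $k>(n+2)/2$ put
\[
\cM_{n,k}(E)=H^{n+1}_{\cM}(E^n,\Q(k))^{\varepsilon}=\CH^k(E^n,2k-n-1)_{\Q}^{\varepsilon}.
\]
When $K=\Q$, Beilinson \cite{Be1} conjectured that the regulator maps the integral part of $\cM_{n,k}(E)$ isomorphically onto a $\Q$-structure of real Deligne cohomology, and that its determinant computes $L(\Sym^nE,k)$. The first difficulty with this conjecture is to find any class with nonzero regulator.

For $k=n+1$ such classes come from torsion points, by work of Bloch \cite{Bl} and Beilinson \cite{Be2}. Their regulators are Eisenstein--Kronecker series, and their expected relation to $L(\Sym^nE,n+1)$ was formulated by Mestre and Schappacher \cite{MS}, Goncharov \cite{Go1}, and Zagier and Gangl \cite{ZG}. For $n=2$ one obtains the elliptic trilogarithm, in terms of which Samart \cite{Sa} expressed the Mahler measures of three families of $K3$ surfaces. If $E/\Q$ has complex multiplication, the other values of $k$ are covered by Deninger's work on Hecke characters \cite{De}.

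For curves without complex multiplication we know of no earlier class with nonzero regulator in the intermediate range
\begin{equation}\label{E:range}
(n+2)/2<k<n+1,
\end{equation}
whose first member is $(n,k)=(3,3)$. Lemma \cite{Le} has constructed classes for motives of rank four on Siegel threefolds, but we know of no correspondence that carries such classes to $E^3$. The range \eqref{E:range} differs in nature from $k=n+1$. In it the regulator is zero whenever $j(E)$ is transcendental (Proposition~\ref{P:generic}), so no construction that works in families, as the elliptic polylogarithm does, can succeed.

In this paper we construct classes for $(n,k)=(3,3)$. For $a\neq-1,3$ consider the curve and the point
\[
E_a:\ Y^2=X^3+aX^2+aX+1,\qquad P=(0,1).
\]
One has $j(E_a)=256a^3/(a+1)$. Thus $E_a$ is a twist of the curve $y^2=(x-1)(x^2-\frac{s}{s-64})$ of \cite{Sa}, with $s=16(a+1)$. Let $\cT\subset\C$ be the set of $a$ for which $P$ has finite order. We shall see that $\cT$ consists of algebraic numbers. For $a\in\cT$ let $N$ be the order of $P$, choose a function $g$ over $\Q(a)$ with divisor $N(P)-N(-P)$, and define $\kappa\in\Q(a)$ by
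\begin{equation}\label{E:kappa}
\dlog g=N\Bigl(\frac1X+\kappa\Bigr)\frac{dX}{Y}.
\end{equation}
Finally, let $\cH$ be the upper half-plane, $dA$ the Lebesgue measure on $\C$, and
\[
G(t,t')=\log\left|\frac{t-\overline{t'}}{t-t'}\right|>0
\]
the Green function of $\cH$. The regulator of a class $\xi\in\cM_{3,3}(E_a)$ is determined by one complex number $r(\xi)$, defined in \eqref{E:reg} below. Our main result is the following.

\begin{theorem}\label{T:Main}
For every $a\in\cT$ there is an explicit integral class $\xi_a\in\cM_{3,3}(E_a)$, defined over $\Q(a)$, with the following properties.
\begin{enumerate}
\item[(i)] The set $\cT\cap\R$ is dense in $\R$. For every $a\in\cT\cap\R$ one has $\kappa<1$ and $r(\xi_a)=384Ni\,I(a)$, where
\begin{equation}\label{E:Main}
I(a)=\int_{\cH}\int_{\cH}G(t,t')\Bigl(\frac{|t|^2+|t|^{-2}}{2}-\kappa\Bigr)\,d\mu(t)\,d\mu(t')>0
\end{equation}
and $d\mu=\Im(t)\,|t^6+at^4+at^2+1|^{-1}dA$.
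\item[(ii)] For all but finitely many $a\in\cT$, the curve $E_a$ has no complex multiplication and $\xi_a$ has nonzero regulator at some embedding of $\Q(a)$.
\item[(iii)] Let $E/\Q$ be an elliptic curve of conductor $20$ or $24$. Then the regulator on integral classes
\[
\cM_{3,3}(E)_{\mathbb Z}\otimes\R\longrightarrow H^4_{\mathcal D}(E^3_{/\R},\R(3))^{\varepsilon}
\]
is surjective.
\end{enumerate}
\end{theorem}

The class $\xi_a$ is the direct image of a single symbol on the square of a curve of genus two whose Jacobian is isogenous to $E_a^2$. Its boundary is removed by the $\varepsilon$-projector, a device borrowed from the Eisenstein symbol \cite{Be2}. Torsion points on hyperelliptic curves were used to build higher cycles by Collino \cite{Co}, and recently by A'Campo, Bekki and Horawa \cite{ABH} for $K_1$ of the square of a curve of genus two. Our symbol was suggested by the iterated integrals of length three in Hain's mixed Hodge structure on the fundamental group \cite{Ha}, which the proofs do not use.

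We construct the classes and compute their regulators in Section~\ref{Sec:classes}. Parts (i) and (ii) are proved in Section~\ref{Sec:Green}, where we also treat $\Sym^2E\otimes E'$ for an infinite family of pairs of curves over $\Q$. Integrality and part (iii) are proved in Section~\ref{Sec:Lvalues}. We do not prove the identity between $I(a)$ and $L(\Sym^3E_a,3)$ that Beilinson's conjecture predicts. It is stated at the end of that section.

\section{The classes $\xi_{a,b}$}\label{Sec:classes}

It costs nothing to work with two parameters. Let $K\subset\C$, and let $a,b\in K$ be such that $c(X)=X^3+aX^2+bX+1$ has distinct roots. Put
\begin{align*}
E&:\ Y^2=X^3+aX^2+bX+1,\\
E'&:\ Y^2=X^3+bX^2+aX+1,
\end{align*}
and $A=E\times E\times E'$. Let $W$ be the group of automorphisms of $A$ generated by the inversions of the three factors and by the exchange of the first two. If $a=b$, we include in $W$ all permutations of the factors. In both cases $\varepsilon:W\to\{\pm1\}$ is the determinant, and
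\[
e=\frac1{|W|}\sum_{\rho\in W}\varepsilon(\rho)\rho_* .
\]

We use the cubical description of higher Chow groups. Let $\square=\mathbb P^1\setminus\{1\}$. The faces of $\square^2$ are obtained by setting coordinates equal to $0$ or $\infty$. A class $\xi\in\CH^3(A,2)_\Q$ is represented by a combination $\sum n_lZ_l$ of surfaces in $A\times\square^2$ that meet all faces properly, with total boundary zero.

Let $\omega_1,\omega_2,\omega_3$ be the forms $dX/2Y$ on the three factors of $A$, and put
\[
\alpha=\omega_1\wedge\omega_2\wedge\overline{\omega}_3+\omega_1\wedge\overline{\omega}_2\wedge\omega_3+\overline{\omega}_1\wedge\omega_2\wedge\omega_3 .
\]
This is a harmonic form of type $(2,1)$, and $\rho^*\alpha=\varepsilon(\rho)\alpha$ for $\rho\in W$. With
\[
\eta(z_1,z_2)=\log|z_1|\,d\arg z_2-\log|z_2|\,d\arg z_1,
\]
we define
\begin{equation}\label{E:reg}
r(\xi)=\sum_l n_l\int_{Z_l(\C)}\eta(z_1,z_2)\wedge\alpha .
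\end{equation}
The group $H^4_{\mathcal D}(A_\C,\R(3))$ is the space of real classes in $H^{2,1}\oplus H^{1,2}$. The currents in \eqref{E:reg} define Goncharov's regulator \cite{Go2}, which agrees with Beilinson's by \cite{BFT}. So, up to a nonzero constant, $r(\xi)$ is the Poincar\'e pairing of the regulator of $\xi$ with $\alpha$. If $a=b$, then $\alpha$ spans $H^{2,1}(A)^{\varepsilon}$, and $r(\xi)$ determines the regulator of any $\xi\in\cM_{3,3}(E)$.

Now consider the smooth projective curve of genus two
\[
C:\ w^2=c(t^2)=t^6+at^4+bt^2+1 .
\]
Let $\iota$ be its hyperelliptic involution, $\mathcal W$ the divisor of its six points with $w=0$, and $\infty_\pm$ the two points at infinity, where $w/t^3=\pm1$. There are double covers
\begin{align*}
\varphi&:C\to E,& (t,w)&\mapsto(t^2,w),\\
\psi&:C\to E',& (t,w)&\mapsto(t^{-2},wt^{-3}).
\end{align*}
They satisfy $\varphi\circ\iota=-\varphi$, $\varphi(\infty_\pm)=O$ and $\varphi(\mathcal W)\subset E[2]$. For $P=(0,1)\in E'$ one has $\psi^*(\pm P)=2(\infty_\pm)$.

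Assume from now on that $P\in E'$ has finite order $N$. Choose $g\in K(E')$ with divisor $N(P)-N(-P)$. The only poles of $dX/XY$ are simple poles at $\pm P$ with residues $\pm1$, so \eqref{E:kappa} holds on $E'$ for a unique $\kappa\in K$.

On the surface $S=C\times C$, with points $(p_1,p_2)$ and $p_i=(t_i,w_i)$, we define
\[
u=g(\psi(p_1)),\qquad v=\frac{(t_1-t_2)^3}{w_1}.
\]
If $\Delta$ is the diagonal and $\Delta^-$ is the graph of $\iota$, then
\begin{equation}\label{E:div}
\begin{aligned}
\divi u&=2N(\infty_+-\infty_-)\times C,\\
\divi v&=3\Delta+3\Delta^--3\,C\times(\infty_++\infty_-)-\mathcal W\times C .
\end{aligned}
\end{equation}
Let $\Gamma\subset S\times\square^2$ be the closure of the graph of $(u,v)$, and let $\Phi$ be the finite morphism
\[
\Phi:S\to A,\qquad(p_1,p_2)\mapsto\bigl(\varphi(p_1),\varphi(p_2),\psi(p_2)\bigr).
\]

\begin{proposition}\label{P:cycle}
The chain $e\,\Phi_*\Gamma$ meets all faces properly and has boundary zero. It therefore defines a class $\xi_{a,b}\in\CH^3(A,2)_\Q^{\varepsilon}$.
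\end{proposition}

\begin{proof}
The irreducible surface $\Gamma$ lies in no proper face. By \eqref{E:div} the supports of $\divi u$ and $\divi v$ meet in a finite set, so $\Gamma$ meets each face of codimension two in finitely many points. Hence $\Gamma$ meets all faces properly, and so does $\Phi_*\Gamma$.

Every component of $\partial\Gamma$ lies over one of the curves occurring in \eqref{E:div}. The image under $\Phi$ of each of these curves is fixed pointwise by an element $\rho\in W$ with $\varepsilon(\rho)=-1$, as follows.
\begin{center}
\begin{tabular}{|c|c|}
\hline
curve & $\rho(x_1,x_2,x_3)$\\ \hline
$\Delta$ & $(x_2,x_1,x_3)$\\
$\Delta^-$ & $(-x_2,-x_1,x_3)$\\
$\infty_\pm\times C$ and $\mathcal W\times C$ & $(-x_1,x_2,x_3)$\\
$C\times\infty_\pm$ & $(x_1,-x_2,x_3)$\\ \hline
\end{tabular}
\end{center}
Thus each component $Z$ of $\partial\Phi_*\Gamma=\Phi_*\partial\Gamma$ satisfies $\rho_*Z=Z$ for such a $\rho$. Then $eZ=e\rho_*Z=-eZ$, so $eZ=0$.
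\end{proof}

We put $\xi_a=\xi_{a,a}$. The next result shows in particular that $r(\xi_{a,b})$ does not depend on the choice of $g$.

\begin{proposition}\label{P:integral}
Let $dm=|c(t^2)|^{-1}dA$. Then $r(\xi_{a,b})=192N\,J$, where
\begin{equation}\label{E:J}
J=\int_\C\int_\C\log|t_1-t_2|\;\overline{(t_1^2+\kappa)}\;t_1\,\Im(t_2)\,dm(t_1)\,dm(t_2).
\end{equation}
\end{proposition}

\begin{proof}
The integral converges absolutely, because $c(t^2)$ has simple zeros and degree six. Since $\rho^*\alpha=\varepsilon(\rho)\alpha$, we have
\[
r(\xi_{a,b})=\int_S\eta(u,v)\wedge\Phi^*\alpha .
\]
The pull-backs of $dX/2Y$ by $\varphi$ and $\psi$ are $\nu=t\,dt/w$ and $\nu'=-dt/w$. As $\nu\wedge\nu'=0$ on $C$, we get $\Phi^*\alpha=\nu(p_1)\wedge\beta(p_2)$, where
\begin{equation}\label{E:beta}
\beta=\nu\wedge\overline{\nu'}+\overline{\nu}\wedge\nu'=-4\Im(t)\,dm .
\end{equation}
Only the $(0,1)$-part of $\eta(u,v)$ contributes, and the $(0,1)$-part of $d\arg f$ is $i\bar\partial\log|f|=\frac i2\overline{\dlog f}$. Hence
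\[
\eta(u,v)\wedge\Phi^*\alpha=i\,d\bigl(\log|u|\log|v|\,\Phi^*\alpha\bigr)-i\log|v|\;\overline{\dlog u}\wedge\Phi^*\alpha .
\]
The first term integrates to zero. Indeed, after blowing up $S$ so that the curves in \eqref{E:div} have normal crossings, the boundary of a tube of radius $\delta$ around them contributes $O(\delta\log^2\delta)$ to Stokes' formula.

By \eqref{E:kappa} we have $\dlog u=-2N(t^2+\kappa)\,dt/w$ on the first factor, so
\begin{equation}\label{E:first}
\overline{\dlog u}\wedge\nu=-4iN\,\overline{(t^2+\kappa)}\;t\,dm .
\end{equation}
Moreover $\log|v|=3\log|t_1-t_2|-\log|w_1|$. The term $\log|w_1|$ contributes nothing, because $\int_C\beta=0$ by the substitution $t\mapsto-t$. As $S\to\mathbb P^1\times\mathbb P^1$ has degree four, \eqref{E:beta} and \eqref{E:first} give
\[
r(\xi_{a,b})=(-i)\cdot3\cdot4\cdot(-4iN)\cdot(-4)\,J=192N\,J .\qedhere
\]
\end{proof}

\section{Connection with the Green function}\label{Sec:Green}

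For real parameters, the integral \eqref{E:J} can be folded onto the upper half-plane, where its kernel has constant sign.

\begin{proposition}\label{P:real}
Suppose that $K\subset\R$, and let $d\mu=\Im(t)\,dm$ on $\cH$. Then
\begin{equation}\label{E:fold}
r(\xi_{a,b})=384Ni\int_\cH\int_\cH G(t,t')\,(|t|^2-\kappa)\,d\mu(t)\,d\mu(t').
\end{equation}
If $a=b$, this double integral equals the integral $I(a)$ in \eqref{E:Main}.
\end{proposition}

\begin{proof}
Here $\kappa$ is real and $dm$ is invariant under complex conjugation. So the function
\[
U(t)=\int_\C\log|t-t'|\,\Im(t')\,dm(t')
\]
satisfies $U(\bar t)=-U(t)$, and $U(t)=-\int_\cH G(t,t')\,d\mu(t')$ for $t\in\cH$. The function $h(t)=(\bar t^{\,2}+\kappa)t$ satisfies
\[
h(t)-h(\bar t)=2i(\kappa-|t|^2)\Im(t).
\]
Therefore
\[
J=\int_\C hU\,dm=2i\int_\cH(\kappa-|t|^2)\,U(t)\,d\mu(t),
\]
and \eqref{E:fold} follows from Proposition~\ref{P:integral}.

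Let $a=b$. The inversion $t\mapsto1/\bar t$ is a hyperbolic isometry of $\cH$, so it preserves $G$. It multiplies $\Im(t)$, $dA$ and $|c(t^2)|$ by $|t|^{-2}$, $|t|^{-4}$ and $|t|^{-6}$ respectively, the last because $c$ is real and palindromic. Hence it preserves $\mu$. Applying it to both variables replaces $|t|^2$ by $|t|^{-2}$ in \eqref{E:fold}. The mean of the two expressions is $I(a)$.
\end{proof}

Since $|t|^2+|t|^{-2}\geq2$, it remains to bound $\kappa$.

\begin{lemma}\label{L:kappa}
If $a\in\cT\cap\R$, then $\kappa<1$.
\end{lemma}

\begin{proof}
We have $c(X)=(X+1)q(X)$, where
\[
q(X)=X^2+(a-1)X+1=(X+1)^2-(3-a)X .
\]
Along the real locus of $E_a$, the form \eqref{E:kappa} equals $d\log|g|$. We distinguish three cases.

\begin{case}
$a>3$
\end{case}
The roots of $q$ are $\lambda<-1$ and $1/\lambda\in(-1,0)$. The real oval over $[\lambda,-1]$ avoids $\pm P$, so
\[
\int_\lambda^{-1}\Bigl(\frac1X+\kappa\Bigr)\frac{dX}{\sqrt{c(X)}}=0 .
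\]
Thus $\kappa$ is a weighted mean of $-1/X$ over $(\lambda,-1)$, and $\kappa<1$.

\begin{case}
$a<-1$
\end{case}
The roots of $q$ are positive. Let $\lambda$ be the larger one. The same argument, applied to the real component over $[\lambda,\infty]$, gives $\kappa<0$.

\begin{case}
$-1<a<3$
\end{case}
Now $q>0$ on $\R$. The branch $Y>0$ runs from $T=(-1,0)$ to $O$ through $P$, where $X$ is a local parameter. The function $Q\mapsto g(Q)g(-Q)$ is constant, so $|g(T)|=|g(O)|$. Hence, taking principal values at $X=0$,
\[
\mathrm{p.v.}\int_{-1}^\infty\Bigl(\frac1X+\kappa\Bigr)\frac{dX}{\sqrt{c(X)}}=0 .
\]
The difference $(X+1)^2-q(X)=(3-a)X$ has the sign of $X$. Comparing the integrands pointwise, we obtain
\begin{align*}
(1-\kappa)\int_{-1}^\infty\frac{dX}{\sqrt{c(X)}}
&=\mathrm{p.v.}\int_{-1}^\infty\frac{\sqrt{X+1}}{X\sqrt{q(X)}}\,dX\\
&>\mathrm{p.v.}\int_{-1}^\infty\frac{dX}{X\sqrt{X+1}}
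=\mathrm{p.v.}\int_0^\infty\frac{2\,dz}{z^2-1}=0 .\qedhere
\end{align*}
\end{proof}

We shall use three known results about a non-isotrivial elliptic scheme over a curve $B$, defined over a number field, and a section of infinite order.
\begin{enumerate}
\item[(A)] (Manin \cite{Ma}.) On no disc in $B(\C)$ is an elliptic logarithm of the section a linear combination of the periods with constant coefficients.
\item[(B)] (Andr\'e \cite{An}; see also \cite{Hab}.) There are only finitely many points of $B$ at which the fibre has complex multiplication and the section is torsion.
\item[(C)] (DeMarco and Mavraki \cite{DM}.) Along any sequence of distinct points at which the section is torsion, the Galois orbits equidistribute with respect to a probability measure whose support is all of $B(\C)$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{T:Main}(i) and (ii)]
The abscissa of $2P$ on $E_a$ is $a^2/4-a$. So $P$ has order $4$ for $a=2$ and order $3$ for $a=4$. In characteristic zero a torsion section has the same order on all smooth fibres. Hence $P$ is a section of infinite order, and $\cT\subset\overline{\Q}$.

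(i) For real $a$, the point $2P$ lies on the identity component of $E_a(\R)$. Locally in $a$, its elliptic logarithm is therefore $\theta(a)\Omega(a)$, where $\Omega$ is the real period and $\theta$ is real-valued. Both functions extend holomorphically to nearby complex $a$. By (A), $\theta$ is constant on no interval, so it takes rational values on a dense set. Thus $\cT\cap\R$ is dense in $\R$. The other assertions follow from Proposition~\ref{P:real} and Lemma~\ref{L:kappa}.

(ii) The assertion about complex multiplication is (B). For any complex $a\neq-1,3$, let $\kappa(a)$ be the unique number for which all periods of $(1/X+\kappa(a))\,dX/Y$ are purely imaginary. It solves a nonsingular system of two real linear equations whose coefficients are periods, so it is continuous in $a$. It agrees with $\kappa$ on $\cT$, since the periods of $\dlog g$ lie in $2\pi i\mathbb Z$.

Define $J(a)$ by \eqref{E:J} with $b=a$ and $\kappa=\kappa(a)$. Let $a$ vary in a compact subset of $\C\setminus\{-1,3\}$. Then $|c(t^2)|^{-1}$ is uniformly bounded in $L^{3/2}$ and is uniformly $O(|t|^{-6})$ at infinity. So the integrands are uniformly integrable with uniformly small tails, and $J(a)$ is continuous. By (i) we have $J(4)\neq0$, so $J$ has no zero on some disc $D$ around $4$.

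By (C), all but finitely many $a\in\cT$ have a Galois conjugate in $D$. At the corresponding embedding of $\Q(a)$, the regulator of $\xi_a$ is nonzero by Proposition~\ref{P:integral}.
\end{proof}

If the condition $a=b$ is dropped, the same classes give infinitely many examples over $\Q$.

\begin{proposition}\label{P:triple}
Let $z\leq0$ be rational, and let
\[
E:\ Y^2=X^3+2zX^2+z^2X+1,\qquad E':\ Y^2=X^3+(zX+1)^2 .
\]
Then $\xi_{2z,z^2}\in\CH^3(E\times E\times E',2)_\Q$ has nonzero regulator on $\Sym^2H^1(E)\otimes H^1(E')$. If $z=-1/p$ for a prime $p>3$, then $E$ and $E'$ have no complex multiplication and are not isogenous over $\overline{\Q}$.
\end{proposition}

\begin{proof}
Both cubics have discriminant $4z^3-27\neq0$. The point $P\in E'$ has order $3$, and we may take $g=(Y-zX-1)/(Y+zX+1)$. Then $\dlog g=(3+zX)\,dX/XY$, so $\kappa=z/3\leq0$. The integral in \eqref{E:fold} is therefore positive.

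For $z=-1/p$ one finds
\[
j(E)=\frac{-256}{p^3(27p^3+4)},\qquad j(E')=\frac{-256(6p^3+1)^3}{p^9(27p^3+4)} .
\]
These are not integers, so neither curve has complex multiplication. If the curves were linked by a cyclic isogeny of degree $d$, Tate's uniformization would show that the ratio of the valuations of $j(E')$ and $j(E)$ lies in $d\,\Q^{\times2}$ at every prime where they are negative. But this ratio is $3$ at $p$ and $1$ at the primes dividing $27p^3+4$.
\end{proof}

We now show that the algebraicity of $j(E_a)$ is indispensable in Theorem~\ref{T:Main}. The argument is a standard use of weights. Compare Collino's vanishing theorem for $K_2$ of very general curves of genus at least two \cite{Co}.

\begin{proposition}\label{P:generic}
Let $E/\C$ have transcendental $j$-invariant. If $n\geq1$, $k>(n+2)/2$ and $k\neq n+1$, then the regulator vanishes on $\cM_{n,k}(E)$.
\end{proposition}

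\begin{proof}
Spread out $E$ and a given class over a smooth variety over $\overline{\Q}$. The function $j$ is not constant on this variety. Restricting to a suitable smooth complex affine curve $B$, we obtain a non-isotrivial elliptic scheme $\mathcal E\to B$ with $E$ as a fibre, such that the class extends to the fibre power $\mathcal X=\mathcal E^n$. The regulator of the extension lies in absolute Hodge cohomology \cite{Be3}, whose $\varepsilon$-part is an extension of
\[
\Hom_{\mathrm{MHS}}\bigl(\R(-k),H^{n+1}(\mathcal X)^\varepsilon\bigr)
\quad\text{by}\quad
\Ext^1_{\mathrm{MHS}}\bigl(\R(-k),H^{n}(\mathcal X)^\varepsilon\bigr).
\]
It suffices to show that both groups vanish.

Let $\mathcal V$ be the $n$th symmetric power of the local system formed by the $H^1$ of the fibres. Its monodromy comes from a subgroup of finite index in $SL_2(\mathbb Z)$, so $H^n(\mathcal X)^\varepsilon=H^0(B,\mathcal V)=0$. Next, $H^{n+1}(\mathcal X)^\varepsilon=H^1(B,\mathcal V)$. By \cite{Zu}, its parabolic part has weight $n+1$, and the quotient embeds in the sum over the punctures of the coinvariants of local monodromy, twisted by $\R(-1)$. These have weight $n+2$ where $j$ is finite and weight $2n+2$ where $j$ has a pole. None of these three weights equals $2k$.
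\end{proof}

\section{Connection with special values of $L$-functions}\label{Sec:Lvalues}

Beilinson's conjecture concerns the subspace $\cM_{3,3}(E)_{\mathbb Z}$ of integral classes, which we understand in the sense of Scholl \cite{Sc1}. We use the following consequence of the main theorem of \cite{Sc2}. Let $A$ be a product of $d$ smooth projective curves over a number field $K$, let $k\geq d$, and let $0<i\leq2k-1$. Then a class in $H^i_{\cM}(A,\Q(k))$ is integral if its image in $H^i(A_{K_{\mathfrak p}},\Q_\ell(k))$ vanishes for every finite place $\mathfrak p$ and every prime $\ell$ not below $\mathfrak p$.

\begin{proposition}\label{P:integrality}
For an elliptic curve $E$ over a number field $K$, every class in $\cM_{3,3}(E)$ is integral.
\end{proposition}

\begin{proof}
We apply Scholl's theorem with $d=k=3$ and $i=4$. By the Hochschild--Serre spectral sequence,
\[
H^4(E^3_{K_{\mathfrak p}},\Q_\ell(3))^\varepsilon=H^1(K_{\mathfrak p},V),\qquad V=\Sym^3V_\ell E .
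\]
To show that this group vanishes, we may enlarge $K_{\mathfrak p}$ and assume that the reduction is good or split multiplicative. Since $V^*(1)\cong V(-2)$, local duality and the Euler characteristic formula give
\[
\dim H^1(K_{\mathfrak p},V)=\dim H^0(K_{\mathfrak p},V)+\dim H^0(K_{\mathfrak p},V(-2)).
\]
In the case of good reduction, $V$ and $V(-2)$ are pure of weights $-3$ and $1$. In the split multiplicative case, their inertia invariants are $\Q_\ell(3)$ and $\Q_\ell(1)$. Both terms on the right therefore vanish.
\end{proof}

In particular, all the classes $\xi_a$ are integral.

\begin{proof}[Proof of Theorem~\ref{T:Main}(iii)]
We saw that $2$ and $4$ lie in $\cT$. With $x=X+1$, the corresponding curves are
\[
E_2:\ Y^2=x^3-x^2+x,\qquad E_4:\ Y^2=x^3+x^2-x .
\]
Their conductors are $24$ and $20$, and there is just one isogeny class of each of these conductors \cite{Cr}. Their $j$-invariants are $2048/3$ and $16384/5$, so they have no complex multiplication. Isogenous curves have isomorphic Chow motives, so it suffices to treat $E_2$ and $E_4$.

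The space $(H^{2,1}\oplus H^{1,2})^\varepsilon$ has dimension two, and complex conjugation on $E^3(\C)$ exchanges its two summands. Hence $H^4_{\mathcal D}(E^3_{/\R},\R(3))^\varepsilon$ is a line. It is spanned by the regulator of the integral class $\xi_a$, which is nonzero by part (i).
\end{proof}

We end with the formula that remains open. Let $a\in\{2,4\}$, and write the period lattice of $E_a$ as $\Omega(\mathbb Z+\mathbb Z\tau)$ with $\Omega$ real and $\tau\in\cH$. The functional equation relates $L(\Sym^3E_a,3)$ to the derivative at the simple zero $s=1$. Beilinson's conjecture, applied to $\xi_a$, predicts that
\[
L'(\Sym^3E_a,1)\ \stackrel{?}{\sim}_{\Q^\times}\ \frac{I(a)}{\pi^3\Im(\tau)},
\]
where $\sim_{\Q^\times}$ denotes equality up to a nonzero rational factor. Theorem~\ref{T:Main} shows that the right-hand side is a nonzero regulator. We have neither proved this relation nor tested it numerically.

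\end{document}
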